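\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbf G}\newcommand{\Lf}{\mathfrak L}\newcommand{\Mf}{\mathfrak M}
\newcommand{\Mat}{\mathrm{Mat}}\newcommand{\Sym}{\mathrm{Sym}}\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\rk}{\operatorname{rk}}\newcommand{\meas}{\operatorname{meas}}
\newcommand{\diag}{\operatorname{diag}}\newcommand{\ex}{\mathrm e}

\begin{document}

\title[Representations of quadratic forms with side conditions]{A local-global principle for representations of quadratic forms with polynomial side conditions}
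\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q$ be a positive definite integral quadratic form in $n$ variables. We prove a local-global principle for integral $n\times m$ matrices which have a prescribed Gram matrix and satisfy $R$ further polynomial equations. For equations of large rank, it suffices that $n-m$ exceed a constant independent of $m$. For generic quadratic equations, $R$ may be as large as a constant times $(n-m)\min(n-m,m)$.

This gives systems of quadratic equations, a positive proportion of them generic, which satisfy the integral Hasse principle with $2+\varepsilon$ variables per equation. The square-root barrier is at $4$. The proof applies equidistribution of semisimple adelic periods and the circle method on mutually orthogonal subspaces.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

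The main general tool for solving systems of equations in integers is the circle method. For a smooth system of $r$ quadratic equations, Birch \cite{Bi} needed about $2r^2$ variables. Rydin Myerson \cite{RM} reduced this to $9r$, and Kim and Yeon \cite{KY} recently reached $4r+1$. With fewer variables, even square-root cancellation in the exponential sums leaves an error as large as the main term. On the other hand, a count of possible values suggests that a little over $2r$ variables should often suffice.

Homogeneous dynamics reaches this range for one classical system. Let $Q$ be a positive definite quadratic form on $\Z^n$ with integral Gram matrix. For an $n\times m$ matrix $X$, write $Q[X]$ for the Gram matrix of its columns. Hsia, Kitaoka and Kneser \cite{HKK} proved a local-global principle for $Q[X]=T$ when $n\ge 2m+3$. For primitive representations, Ellenberg and Venkatesh \cite{EV} reached bounded codimension $n-m$ using unipotent flows. Einsiedler, Lindenstrauss, Mohammadi and Wieser \cite{ELMW} then gave an effective theorem for all $n\ge m+3$; see also \cite{KWY} for $(m,n)=(2,4)$. In this range there are about $m^2/2$ equations in about $m^2$ variables.

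These dynamical arguments depend on the solutions forming an orbit of the orthogonal group. A single further equation will in general destroy this structure, and when $n<2m$ the enlarged system also lies beyond the square-root barrier. We show that the local-global principle nevertheless survives the addition of many equations, each of which may involve all the variables.

\subsection{The local-global principle}
Let $F=(F_1,\dots,F_R)$, $R\geq1$, be integral forms on $\Mat_{n\times m}$ of degrees $d_1,\dots,d_R\ge1$. We study
\begin{equation}\label{eq:main}
\Phi(X):=(Q[X],F(X))=(T,a).
\end{equation}
Call $X$ \emph{regular} if $\Phi$ is a submersion at $X$ and $\det Q[X]\ne0$. We put $\Z_\infty=\R$.

\begin{definition}\label{def:LG}
The pair $(Q,F)$ \emph{satisfies the local-global principle} if there is a finite set of primes $\Sigma_0$ with the following property. Let $\Sigma\supset\Sigma_0\cup\{\infty\}$ be a finite set of places. For $v\in\Sigma$ let $\mathcal U_v\subset\Mat_{n\times m}(\Z_v)$ be open, and let $\Omega_v$ be a compact set of values taken by $\Phi$ at regular points of $\mathcal U_v$. Then for all sufficiently large $P$, and all $(T,a)\in\Sym_m(\Z)\times\Z^R$ with
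\[
\bigl(P^{-2}T,(P^{-d_i}a_i)_i\bigr)\in\Omega_\infty,\qquad (T,a)\in\Omega_p\quad(p\in\Sigma),
\]
the system \eqref{eq:main} has an integral solution with $X/P\in\mathcal U_\infty$ and $X\in\mathcal U_p$ for $p\in\Sigma$.
\end{definition}

Thus uniformly non-singular local solutions at finitely many places give a global solution, and weak approximation holds.

\subsection{Systems of quadratic equations}

\begin{theorem}\label{thm:quad}
Let $n>m$ and suppose that
\[
R\le 10^{-7}(n-m)\min(n-m,m).
\]
There is a dense Zariski open set of $R$-tuples of quadratic forms on $\Mat_{n\times m}$ such that $(Q,F)$ satisfies the local-global principle for every integral $F$ in this set. The number of solutions in Definition~\ref{def:LG} is $\gg P^{m(n-m)/3}$.
\end{theorem}

Take $0<\varepsilon<1$, $m$ large, $n=\lceil(1+\varepsilon)m\rceil$ and $R=\lfloor10^{-7}\varepsilon^2m^2\rfloor$. Then \eqref{eq:main} has fewer than $2+3\varepsilon$ variables per equation, and a positive proportion of its equations are generic.

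There are $\gg P^{m(m+1)+2R}$ admissible right-hand sides and only $O(P^{nm})$ matrices of size $P$. So the principle fails with fewer than $2$ variables per equation, that is, for $R>m(n-m-1)/2$. When $n-m\ge\varepsilon m$, the range of $R$ in the theorem is therefore best possible up to a factor depending on $\varepsilon$.

\subsection{Side conditions of arbitrary degree}
The \emph{rank} $\rk G$ of a form $G$ is the codimension of $\{\nabla G=0\}$ over an algebraic closure. A non-zero linear form has infinite rank. For $Y\in\Mat_{n\times s}$, we write $(Y,0)$ for the $n\times m$ matrix obtained by appending zero columns. Put $B_d=2^{d+2}d^2(2d+1)^d$.

\begin{theorem}\label{thm:gen}
Let $d\ge\max(2,d_1,\dots,d_R)$ and $1\le s\le m$. Put $r=\frac12s(s+1)+R$ and $k_0=13B_dr^2$. Suppose that $n\ge m+k_0$. Suppose also that every non-trivial linear combination of forms $F_i(Y,0)$ of equal degree has rank at least $k_0$, and that in degree two this remains so after adding any linear combination of the entries of $Q[Y]$.

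Then $(Q,F)$ satisfies the local-global principle, with $\gg P^{m(n-m-k_0)}$ solutions.
\end{theorem}

Here linear combinations have complex coefficients. The point is that $k_0$ does not depend on $m$. For example, with $s=1$ the theorem applies to any form $F$ of degree at least $3$ whose restriction to the first column is non-singular. For linear equations no rank hypothesis is needed.

\begin{corollary}\label{cor:lin}
If $F_1,\dots,F_R$ are linearly independent linear forms and $n\ge m+52B_2R^4$, then $(Q,F)$ satisfies the local-global principle.
\end{corollary}

\subsection{Scope and earlier work}
We know of no earlier result of this kind for $n<2m$. Our theorems build on \cite{ELMW} and do not supersede it. They do not strengthen its equidistribution theorem, and they say nothing in small codimension. They also fall short of an asymptotic formula: our lower bounds are smaller by a power of $P$ than the expected order $P^{m(n-m-1)-\sum d_i}$. Since the Gram equations are special, Theorem~\ref{thm:quad} does not improve on \cite{KY} for general smooth systems.

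Several tools are borrowed. The Weyl estimate is Birch's, and the descent through the degrees follows Schmidt \cite{Sc} and Browning and Heath-Brown \cite{BHB}. Repulsion of large values is due to Bentkus and G\"otze \cite{BG}, and we use it as in \cite{RM}. That argument needs every form in the pencil to have rank at least a multiple of the number of equations. This fails for Gram equations, which we treat separately in Lemma~\ref{lem:symp}. Passing to an overlattice of large minimum is a strategy of Kitaoka \cite{Ki}. For refinements of \cite{EV} close to those of \S\ref{sec:rep}, see Schulze-Pillot \cite{SP}.

\section{Notation and preliminaries}

We write $|\cdot|$ for the supremum norm, $\|\cdot\|$ for the distance to the nearest integer point, and $\ex(x)=e^{2\pi ix}$. Throughout, $d\ge2$ bounds the degrees, and fields have characteristic $0$ or greater than $d$.

\subsection{Rank}
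Let $G$ be a form of degree $e$ in $N$ variables. Define the vector-valued multilinear map $\Gamma_G$ by $\langle\Gamma_G(h_1,\dots,h_{e-1}),z\rangle=\partial_{h_1}\cdots\partial_{h_{e-1}}\partial_zG$. We use three standard facts.
\begin{itemize}
\item[(R1)] The rank does not increase on restriction to a subspace.
\item[(R2)] The critical locus of a polynomial with leading form $G$ has codimension at least $\rk G$.
\item[(R3)] For $e\ge2$, the variety $\{\Gamma_G=0\}$ has codimension at least $\rk G$.
\end{itemize}
Each follows from the lower bound for the dimension of an intersection of cones. One intersects with the subspace, the hyperplane at infinity, and the diagonal $h_1=\dots=h_{e-1}$, respectively.

Fix $1\le s\le m$ and put $r=\frac12s(s+1)+R$. For a field $K$ and a subspace $V\subset K^n$, define a system of $r$ forms on $V^s$ by
\[
\Phi_V(Y)=(Q[Y],F(Y,0)).
\]
We say that $c\in\overline K^r$ \emph{involves $F$} if one of its last $R$ coordinates is non-zero. Let $\rho(V)$ be the least rank of $c\cdot\Phi_V$, over all $c$ which involve $F$ and are supported on components of a single degree. By (R1), $\rho$ is monotone in $V$.

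If $c\neq0$ does not involve $F$, then $c\cdot\Phi_V=\operatorname{tr}(C\,Q[Y])$ for a symmetric matrix $C\ne0$. For non-degenerate $V$, this form has rank $\dim V\cdot\rk C$, and its critical points satisfy $YC=0$.

\subsection{Restriction to subspaces}

\begin{lemma}\label{lem:restr}
If $\rho(\C^n)\ge2b+r$ and $n\ge j\ge2b+r+s$, then $\{V\in\Gr(j,n):\rho(V)<b\}$ has codimension at least $b$.
\end{lemma}

\begin{proof}
It suffices to bound the codimension of the set of $E\in\Mat_{n\times j}$ for which one of the forms $U\mapsto G(EU)$ on $\Mat_{j\times s}$ has rank less than $b$. Here $G=c\cdot\Phi_{\C^n}$, and up to scaling $c$ runs over a family of dimension at most $r-1$.

A non-zero linear $G$ vanishes identically on the matrices $EU$ only for $E$ in a set of codimension at least $j$. So linear forms contribute codimension at least $j-r+1$.

For higher degree, consider the set $I_G$ of pairs $(E,U)$ with $E^{t}\nabla G(EU)=0$. The pairs with $\rk U<s$ have codimension $j-s+1$. For fixed $U$ of rank $s$, change basis so that $E=(EU,E_2)$. Then either $\nabla G(EU)=0$, or each of the $j-s$ columns of $E_2$ satisfies a non-trivial linear condition. Hence $I_G$ has codimension at least $2b+r$, and $\bigcup_GI_G$ has codimension at least $2b$. Over the matrices $E$ in question, its fibres have codimension less than $b$. The lemma follows.
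\end{proof}

\section{Outline of the proof}

\subsection{Standing assumptions}
Until \S\ref{sec:deduce} we fix integers $s,j,b$ with $1\le s\le m$ and $n\ge m+4j+6$, and we assume
\begin{equation}\label{eq:H}
\{V\in\Gr(j,n):\rho(V)<b\}\ \text{ has codimension greater than }R.
\end{equation}
We also assume that we are in one of two cases:
\begin{itemize}
\item[(Q)] all $F_i$ are quadratic, $b\ge64r$ and $j\ge32s$;
\item[(G)] $j\ge b\ge B_dr^2$.
\end{itemize}

\begin{theorem}\label{thm:tech}
Under the standing assumptions, $(Q,F)$ satisfies the local-global principle, with $\gg P^{m(n-m-2j-6)}$ solutions.
\end{theorem}

\subsection{Strategy}
We choose a rational subspace $V$ of dimension $2j$, independent of $P$, and look for solutions
\[
X=Z+(Y,0),\qquad Z\in(V^\perp)^m,\quad Y\in V^s.
\]
For any $T_1\in\Sym_s$, such a matrix solves \eqref{eq:main} if
\begin{gather}
Q[Z]=T-\diag(T_1,0),\label{eq:Z}\\
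Q[Y]=T_1,\qquad F(Z+(Y,0))=a.\label{eq:Y}
\end{gather}
The system \eqref{eq:Z} has few variables per equation, but it defines a homogeneous variety. We solve it by dynamics in \S\ref{sec:rep}. We have only coarse control over the resulting $Z$. However, $Z$ enters \eqref{eq:Y} only through terms of lower order, and \eqref{eq:Y} has many variables per equation. In \S\ref{sec:circle} we solve it by the circle method, uniformly in $Z$. In \S\ref{sec:choice} we show that $V$ can be chosen so that no new local obstruction appears.

\section{Representations with approximation}\label{sec:rep}

Let $(W,Q)$ be a positive definite rational quadratic space and $\Lf\subset W$ an integral lattice. Let $\Sigma$ be a finite set of places containing $2$ and $\infty$. Write $\Z_\Sigma$ for the ring of rationals that are integral outside $\Sigma$.

\begin{proposition}\label{prop:rep}
Suppose that the form on $\Lf/p\Lf$ has rank at least $m+6$ for all $p\notin\Sigma$. For $v\in\Sigma$, let $Z_v\in W_v^m$ satisfy $\det Q[Z_v]\ne0$, and let $\mathcal V_v$ be a neighbourhood of $Z_v$. Then there are neighbourhoods $\mathcal T_v$ of $Q[Z_v]$ with the following property.

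If $P$ is large and $T'\in\Sym_m(\Z_\Sigma)$ satisfies $T'/P^2\in\mathcal T_\infty$ and $T'\in\mathcal T_p$ for $p\in\Sigma$, then there are $\gg P^{m(\dim W-m-6)}$ tuples $Z\in W^m$ with
\[
Q[Z]=T',\quad Z/P\in\mathcal V_\infty,\quad Z\in\mathcal V_p\ \ (p\in\Sigma),\quad Z\in\Lf_p^m\ \ (p\notin\Sigma).
\]
\end{proposition}

\subsection{The dynamical input}
Let $\G$ be the spin group of $W$. Let $\pi:\G\to\mathrm{SL}_\ell$ be its action on $W$ in a basis of $\Lf$. Brackets denote images in $\mathrm{SL}_\ell(\Q)\backslash\mathrm{SL}_\ell(\A)$.

\begin{theorem}[{\cite[Cor.~2.3]{ELMW}}]\label{thm:ELMW}
There is $\delta_0>0$ such that the following holds. Let $W_0\subset W$ be a subspace of codimension at least $3$, with pointwise stabilizer $\mathbf H<\G$. For every $C^1$-function $f$ of level $L$ on $[\pi(\G(\A))]$,
\[
\Bigl|\int_{[\pi(\mathbf H(\A))]}f-\int_{[\pi(\G(\A))]}f\Bigr|\ll_{\Lf}\Bigl(\min_{0\ne w\in W_0\cap\Lf}Q(w)\Bigr)^{-\delta_0}\|f\|_{C^1}L,
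\]
where both integrals use the invariant probability measures.
\end{theorem}

\subsection{An overlattice of large minimum}
We have no information on $T'$ outside $\Sigma$, so it need not be primitively represented there. The next lemma repairs this.

\begin{lemma}\label{lem:over}
Fix integers $q,H\ge1$. Let $\Mf=\Z^m$ carry a positive definite form $T'\in\Sym_m(\Z_\Sigma)$ with $qT'$ integral. If $\min\Mf$ is large in terms of $m,q,H$, there is a lattice $\Mf'\supset\Mf$ with $\min\Mf'>H$ such that:
\begin{itemize}
\item $\Mf'_p=\Mf_p$ for $p\in\Sigma$;
\item for $p\notin\Sigma$, $\Mf'_p$ is integral and its reduction modulo $p$ has rank at least $m-4$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Mf''$ agree with $\Mf$ at $p\in\Sigma$, and be a maximal integral overlattice of $\Mf_p$ at $p\notin\Sigma$. For $p\notin\Sigma$, the radical of $\Mf''/p\Mf''$ has dimension at most $2$. Otherwise it would contain a non-zero class $x$ with $p^2\mid T'[x]$, and we could adjoin $x/p$.

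Since $\min\Mf''\ge1/q$, there are $O_{m,q,H}(1)$ non-zero vectors of norm at most $H$ in $\Mf''$. Each has order at least $(\min\Mf/H)^{1/2}$ in $\Mf''/\Mf$. A random character of this finite group kills an element of order $t$ with probability $1/t$. So some character kills none of these vectors. Let $\Mf'\subset\Mf''$ be its kernel.

As $\Mf''/\Mf'$ is cyclic, the image of $\Mf'$ in $\Mf''/p\Mf''$ has codimension at most $1$. The form on this image therefore has rank at least $m-4$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:rep}}
\textsc{Step 1: One solution.} In this step we only assume rank at least $m+5$ modulo each $p\notin\Sigma$. Fix a large $H$. For bounded $\mathcal T_p$ the denominator of $T'$ is bounded, and for small $\mathcal T_\infty$ its minimum is $\gg P^2$. So Lemma~\ref{lem:over} provides $\Mf'$ once $P$ is large.

We first choose local isometric embeddings $\iota_v$ of $(\Q_v^m,T')$ in $W_v$. For $v\in\Sigma$, the inverse function theorem gives $\iota_p$ close to $Z_p$ and $\iota_\infty/P$ close to $Z_\infty$. For $p\notin\Sigma$, the lattice $\Mf'_p$ is the orthogonal sum of a unimodular lattice of rank $m-t$ and $t\le4$ lattices of rank one. Each of the latter embeds primitively in a hyperbolic plane. So $\Mf'_p$ embeds primitively in a unimodular lattice of rank at most $m+4$. At odd $p$, unimodular lattices are classified by rank and determinant, and $\Lf_p$ has a unimodular summand of rank $m+5$. Hence there is a primitive embedding $\iota_p:\Mf'_p\to\Lf_p$.

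By the Hasse--Minkowski theorem there is a rational isometric embedding $\iota$. We may take $\iota_p=\iota$ for almost all $p$. By Witt's theorem, $\iota$ and $\iota_v$ differ by an element of $\mathrm{SO}(W_v)$. We may multiply it by any element of the stabilizer of $\iota$. That stabilizer has surjective spinor norm at every prime, as the codimension is at least $3$ \cite[91:6]{OM}. Thus there is $g\in\G(\A)$ with $\iota=\pi(g_v)\iota_v$ for all $v$. Since $\G(\Q)\backslash\G(\A)$ is compact, we may move $\iota$ by $\G(\Q)$ so that $g$ lies in a fixed compact set.

If $\iota x\in\Lf$, then $\iota_px\in\pi(g_p)^{-1}\Lf_p$ for all $p$. So $q'x\in\Mf'$ for a fixed integer $q'$, independent of $H$. Therefore $W_0=\iota(\Q^m)$ satisfies $\min(W_0\cap\Lf)\gg H$.

Let $\mathcal K=\prod\mathcal K_v$ be an open neighbourhood of the identity in $\G(\A)$, with $\mathcal K_v$ small for $v\in\Sigma$ and $\mathcal K_p$ preserving $\Lf_p$ otherwise. Fix a non-zero $C^1$-function $f\ge0$ supported in $[\pi(\mathcal K)]$. The functions $f(\cdot\,\pi(g))$ have bounded level and $C^1$-norm. If $H$ is large enough, Theorem~\ref{thm:ELMW} gives
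\[
\pi(hg)=\gamma\,\pi(k)\quad\text{for some }h\in\mathbf H(\A),\ k\in\mathcal K,\ \gamma\in\mathrm{SL}_\ell(\Q).
\]
Then $Z=\gamma^{-1}\iota$ is rational and equals $\pi(k_v)\iota_v$ at every place. It has the required properties.

\textsc{Step 2: Many solutions.} We choose independent vectors $w_1,\dots,w_{m+6}\in W$ successively. We maintain that $\Lf\cap\langle w_1,\dots,w_i\rangle_\Q$ has a form of rank at least $i-1$ modulo every $p\notin\Sigma$. Equality can hold only for finitely many $p$. At each of these, take a non-degenerate subspace of dimension $i-1$ in the reduction. Require $w_{i+1}$ to lie in $\Lf_p$ and to reduce to an anisotropic vector orthogonal to that subspace. This continues the induction. By weak approximation we may also take $(w_1,\dots,w_m)$ close to $Z_v$ for $v\in\Sigma$.

Let $W'$ be the span of the $w_i$. Multiplying $(w_1,\dots,w_m)$ by a matrix close to the identity gives $Z'_v\in(W'_v)^m$ close to $Z_v$, with the same Gram matrix. Let $Z''$ run over the $m$-tuples in $\Lf\cap W'^\perp$ which are divisible by a suitable fixed integer and have size at most a small multiple of $P$. There are $\gg P^{m(\dim W-m-6)}$ of them. For each, Step 1 in $W'$ represents $T'-Q[Z'']$ by some $Z'$. Take $Z=Z'+Z''$. \qed

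\section{Solving the side conditions}\label{sec:circle}

Let $V\subset\Q^n$ have dimension $2j$ and $\rho(V)\ge b$. Let $E$ be an integral matrix whose columns form a basis of $V$, and let $q_1\geq1$ be an integer. Put $G(u)=q_1\Phi_V(Eu)$ for $u\in\Mat_{2j\times s}$. This is a system of $r$ forms in $N=2js$ variables. Denote their degrees by $e_i$ and put $D=\sum e_i$.

\begin{proposition}\label{prop:circle}
Let $C_0\ge1$ and $\delta>0$, and let $P$ be large in terms of $G,C_0,\delta$. Let $g$ be a system of integral polynomials with leading forms $G$, and put $\tilde g_i(x)=P^{-e_i}g_i(Px)$. Suppose that:
\begin{enumerate}
\item the coefficients of $\tilde g$ are at most $C_0$ in absolute value;
\item $\tilde g$ has a real zero $x_0$ with $|x_0|\le C_0$, at which some $r\times r$ minor of the Jacobian is at least $1/C_0$ in absolute value;
\item for every $q$, the proportion of $u$ modulo $q$ with $g(u)\equiv0$ is at least $q^{-r}/C_0$.
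\end{enumerate}
Then $g$ has an integral zero $u$ with $|u/P-x_0|<\delta$.
\end{proposition}

We may assume $\delta<1/2$. Fix a smooth $\omega\ge0$ supported in $|x|<\delta$ and equal to $1$ on $|x|\le\delta/2$. For $\alpha\in(\R/\Z)^r$ and $\Lambda,\Xi\ge1$ put
\begin{gather*}
S(\alpha)=\sum_u\omega(u/P-x_0)\,\ex(\alpha\cdot g(u)),\qquad
\mathcal L(\Lambda)=\{\alpha:|S(\alpha)|\ge P^N/\Lambda\},\\
\mathcal M(\Xi)=\{\alpha:\ \|q\alpha_i\|\le\Xi P^{-e_i}\text{ for some }1\le q\le\Xi\text{ and all }i\}.
\end{gather*}
Implied constants may depend on $G,C_0,\delta$. The main work is the following estimate.

\begin{lemma}\label{lem:large}
We have $\meas\mathcal L(\Lambda)\ll\Lambda^{1/2}P^{-D}$. Moreover, for each $\Lambda$ there is $\Xi$ such that $\mathcal L(\Lambda)\subset\mathcal M(\Xi)$ for all large $P$.
\end{lemma}

\subsection{Weyl differencing}
Let $G_1,\dots,G_t$, $t\le r$, be fixed integral forms of degree $e$. Let $\phi$ be a real polynomial of degree at most $e$, whose part of degree $e$ is $\sum\beta_iG_i$. Let $\psi$ be a smooth function supported in a unit cube, with derivatives of each order bounded. For $L\ge1$ put
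\[
\mathcal S=\sum_{z\in\Z^N}\psi(z/L)\ex(\phi(z)),\qquad \Gamma_\beta=\sum\beta_i\Gamma_{G_i}.
\]
Differencing $e-1$ times and applying Poisson summation gives
\[
(|\mathcal S|/L^N)^{2^{e-1}}\ll L^{-(e-1)N}\sum_{|h_1|,\dots,|h_{e-1}|\le L}(1+L\|\Gamma_\beta(h)\|)^{-N-1}.
\]
Suppose $e\ge2$. Divide $(\R/\Z)^N$ into cubes of side about $1/(4L)$. If two values of $h_{e-1}$ send $\Gamma_\beta(h)$ to the same cube, their difference sends it near zero. Hence
\begin{equation}\label{eq:weyl}
(|\mathcal S|/L^N)^{2^{e-1}}\ll L^{-(e-1)N}\,\#\{|h_i|<3L:\ \|\Gamma_\beta(h)\|<1/(3L)\}.
\end{equation}

\begin{lemma}\label{lem:birch}
Suppose that the vectors $\Gamma_{G_i}(h)$ are linearly dependent only on a variety of codimension at least $\kappa\ge1$. Suppose that $|\mathcal S|\gg L^N/\Lambda$, and let $\Theta$ be a large constant multiple of $\Lambda^{2^e/\kappa}$. If $\Theta\le L$, there is $q\geq1$ with
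\[
q\ll\Theta^{re},\qquad\|q\beta_i\|\ll\Theta^{re}L^{-e}.
\]
\end{lemma}

\begin{proof}
Let $e\ge2$. We use Davenport's shrinking lemma \cite[Lemma 12.6]{Da}. For a real symmetric matrix $M$, let $n(U,\eta)$ count the $x\in\Z^N$ with $|x|<U$ and $\|Mx\|<\eta$. The lemma says that $n(\theta U,\theta\eta)\gg\theta^Nn(U,\eta)$ when $U\geq 2$, $U\eta\le1$ and $0<\theta\le1$.

Apply it to each $h_i$ in \eqref{eq:weyl}. We get $\gg\Lambda^{-2^{e-1}}\Theta^{(e-1)N}$ tuples with $|h_i|<\Theta$ and $\|\Gamma_\beta(h)\|<\Theta^{e-1}L^{-e}$. Only $O(\Theta^{(e-1)N-\kappa})$ of them lie on the exceptional variety. For any other tuple, take $q$ to be the absolute value of a non-zero maximal minor of $(\Gamma_{G_i}(h))_i$, and apply Cramer's rule.

For $e=1$, the vectors $\Gamma_{G_i}$ are constant and independent. Poisson summation gives $\|\Gamma_\beta\|\ll\Lambda^{1/\kappa}/L$, and we conclude in the same way.
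\end{proof}

\subsection{Proof of Lemma~\ref{lem:large} in case (G)}
Every non-trivial combination of forms $G_i$ of equal degree has rank at least $b$. By (R3), Lemma~\ref{lem:birch} applies in each degree with $\kappa=b-r+1\geq b/2$. Let $\alpha\in\mathcal L(\Lambda)$, and let $\Xi$ be a large constant multiple of $\Lambda^{2^drd/\kappa}$. Put
\[
\Xi_{d+1}=\Xi,\qquad \Xi_e=\Xi_{e+1}^{2d+1}.
\]
By the choice of $B_d$, we have $\Xi_1^{rd}\ll\Lambda^{1/2}$. If $\Xi_1>P$, the measure bound is trivial, because $D\le rd$. So assume $\Xi_1\le P$.

We show by descending induction on $e$ that some $q\le\Xi_e$ satisfies $\|q\alpha_i\|\le\Xi_eP^{-e_i}$ whenever $e_i\ge e$. For $e=d+1$ take $q=1$.

Given $q$ for $e+1$, split $S(\alpha)$ into classes $u=u_0+qz$. Split further by a smooth partition of unity at scale $P/\Xi_{e+1}$. Put $L=P/(q\Xi_{e+1})\ge\Xi$. There are $O((P/L)^N)$ pieces, so one of them has size $\gg L^N/\Lambda$.

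For $e_i>e$, write $\alpha_i=a_i/q+\beta_i$ with $|\beta_i|\le\Xi_{e+1}P^{-e_i}$. On our piece, $\ex(a_ig_i(u)/q)$ is constant. The factor $\ex(\beta_ig_i(u))$ has bounded derivatives as a function of $z/L$, so we absorb it into the weight. The remaining phase has degree at most $e$, and its part of degree $e$ is $q^e\sum_{e_i=e}\alpha_iG_i(z)$. Lemma~\ref{lem:birch} gives $q'\le\Xi$ with $\|q'q^e\alpha_i\|\le\Xi L^{-e}$ for $e_i=e$. The denominator $q'q^e$ completes the induction step.

Thus $\mathcal L(\Lambda)\subset\mathcal M(\Xi_1)$. The latter set has measure $\ll\Xi_1^{r+1}P^{-D}\ll\Lambda^{1/2}P^{-D}$. \qed

\subsection{Proof of Lemma~\ref{lem:large} in case (Q)}
We need a bound from the geometry of numbers.

\begin{lemma}\label{lem:symp}
Fix $c_0>0$. For $C\in\Sym_s(\R/\Z)$, let $n(C)$ count the $y\in\Z^s$ with $|y|\le c_0P$ and $\|Cy\|<1/P$. Then for $\lambda\gg1$,
\[
\meas\{C:n(C)\ge P^s/\lambda\}\ll\lambda^{4s}P^{-s(s+1)}.
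\]
\end{lemma}

\begin{proof}
The lattice $\{(y/P,P(Cy-z)):y,z\in\Z^s\}$ is symplectic. Its successive minima therefore satisfy $\mu_i\mu_{2s+1-i}\asymp1$, and $n(C)\ll(\mu_1\cdots\mu_s)^{-1}$. Also $\mu_1\ge1/P$. Round $P\mu_i$ up to a power of two $\ell_i\ge1$. If $n(C)\ge P^s/\lambda$, we obtain independent integer vectors $(y_i,z_i)$, $i\le s$, with
\[
|y_i|\le\ell_i,\qquad|Cy_i-z_i|\le\ell_iP^{-2},\qquad\ell_1\cdots\ell_s\ll\lambda.
\]
There are $O(\lambda^{s+1})$ choices for the $\ell_i$ and $y_i$.

Let the $y_i$ span a space of dimension $s-t$. After a unimodular change of basis, $t$ of the $s$ lattice vectors have $y=0$. So their matrix has a minor of size at least $P^{t-(s-t)}$. Every $s\times s$ minor is $\ll\lambda P^{-s}$, whence $P^{2t}\ll\lambda$.

The coordinates of the vectors $Cy_i$ are integral linear forms in $C$. Among them we can choose $\frac12s(s+1)-\frac12t(t+1)$ independent ones, and these are jointly uniformly distributed modulo one. So each choice of the $\ell_i$ and $y_i$ accounts for measure
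\[
\ll\lambda^sP^{-s(s+1)+t(t+1)}\ll\lambda^{2s}P^{-s(s+1)}.\qedhere
\]
\end{proof}

The gradients of the $G_i$ are independent at a generic point. So Lemma~\ref{lem:birch} with $\kappa=1$ gives the second assertion of Lemma~\ref{lem:large}. It remains to bound the measure.

Let $M_\gamma$ be the Hessian of $\gamma\cdot G$. Let $\mathcal N(\gamma)$ count the $h$ with $|h|<3P$ and $\|M_\gamma h\|<1/(3P)$. The product $S(\alpha+\gamma)\overline{S(\alpha)}$ is a sum of $O(P^N)$ smooth sums, with phases $\gamma\cdot g(u)+\alpha\cdot(g(u)-g(u+h))$. Each phase has quadratic part $\gamma\cdot G$. By \eqref{eq:weyl},
\begin{equation}\label{eq:repel}
\alpha,\ \alpha+\gamma\in\mathcal L(\Lambda)\quad\Longrightarrow\quad\mathcal N(\gamma)\gg P^N\Lambda^{-4}.
\end{equation}
Write $\gamma=(\gamma',\beta)$, where $\beta$ consists of the last $R$ coordinates. Then
\[
M_{(\gamma',0)}h=q_1Q[E]\,h\,C,
\]
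where $C$ is the symmetric matrix with entries $\gamma'$ and doubled diagonal.

\textsc{Step 1: The fibres over $\beta$.} The map $h\mapsto q_1Q[E]h$ is injective. Considering its $2j$ rows, we get $\mathcal N(\gamma',0)\le n(C)^{2j}$ for a suitable $c_0$. The map $\gamma'\mapsto C$ preserves Haar measure. Apply \eqref{eq:repel} and Lemma~\ref{lem:symp} with $\lambda\asymp\Lambda^{2/j}$. It follows that each fibre of $\mathcal L(\Lambda)$ over the last $R$ coordinates has measure
\[
\ll\Lambda^{8s/j}P^{-s(s+1)}\le\Lambda^{1/4}P^{-s(s+1)}.
\]

\textsc{Step 2: Singular values.} We claim that $M_\gamma$ has at least $b/2$ singular values $\gg|\beta|$, uniformly in $\gamma'$. Normalize so that $|\beta|=1$. Write $C=C_1+C_2$, where $C_1$ collects the eigenvalues exceeding a large constant in absolute value.

If $2j\rk C_1\ge b/2$, then $M_{(\gamma',0)}$ has at least $b/2$ large singular values. These survive the bounded perturbation $M_{(0,\beta)}$. Otherwise, replacing $C$ by $C_2$ changes $M_\gamma$ by a matrix of rank less than $b/2$. The new matrix lies in a compact family of matrices of rank at least $\rho(V)\ge b$, so it has $b$ singular values $\gg1$. This proves the claim.

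\textsc{Step 3: The projection to $\beta$.} Let $\sigma_i$ be the singular values of $M_\gamma$. Count first the possible integer points nearest to $M_\gamma h$, and then the $h$ belonging to each. This gives
\[
\mathcal N(\gamma)\ll\prod_i(1+P\sigma_i)\Bigl(1+\min\Bigl(P,\frac1{P\sigma_i}\Bigr)\Bigr).
\]
Suppose $|\gamma|\le\eta\le1$ and $|\beta|\ge1/(\eta P^2)$. Then each factor is $O(P)$, and by Step 2 at least $b/2$ factors are $O(\eta P)$. If $\eta$ is a small multiple of $\Lambda^{-8/b}$, this is incompatible with the conclusion of \eqref{eq:repel}.

Cover $(\R/\Z)^r$ by $O(\eta^{-r})$ cubes of side $\eta$. The part of $\mathcal L(\Lambda)$ in each cube projects to a set of diameter at most $1/(\eta P^2)$. So the projection of $\mathcal L(\Lambda)$ has measure
\[
\ll\eta^{-2r}P^{-2R}\ll\Lambda^{1/4}P^{-2R}.
\]
Together with Step 1 this proves Lemma~\ref{lem:large}. \qed

\subsection{Proof of Proposition~\ref{prop:circle}}
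For $t\in\Z^r$ put
\[
\nu(t)=\sum_{g(u)=t}\omega(u/P-x_0)=\int S(\alpha)\ex(-\alpha\cdot t)\,\mathrm d\alpha.
\]
By Lemma~\ref{lem:large} and dyadic decomposition, $\int|S|\ll P^{N-D}$. The complement of $\mathcal L(\Lambda)$ contributes only $O(\Lambda^{-1/2}P^{N-D})$ to this integral.

Fix a large $\Lambda$ and take $\Xi$ from Lemma~\ref{lem:large}. Put $q=\lfloor\Xi\rfloor!$ and $\eta=1/(\Lambda\Xi)$, and let
\[
\mathcal B=\{t\in q\Z^r:|t_i|\le\eta P^{e_i}\}.
\]
For $t\in\mathcal B$ and $\alpha\in\mathcal M(\Xi)$, we have $\|\alpha\cdot t\|\le r/\Lambda$. Therefore
\begin{equation}\label{eq:compare}
|\nu(t)-\nu(0)|\ll\Lambda^{-1/2}P^{N-D}\qquad(t\in\mathcal B).
\end{equation}

By (1), (2) and the inverse function theorem, the set where $|x-x_0|\le\delta/4$ and $|\tilde g(x)|\le\eta/2$ has measure $\gg\eta^r$. Its dilate by $P$ meets $\gg\eta^r(P/q)^N$ cubes of the grid of side $q$. For large $P$, each of these cubes lies in the region where $|u/P-x_0|\le\delta/2$ and $|\tilde g(u/P)|\le\eta$. By (3), each contains $\gg q^{N-r}$ points with $g(u)\equiv0\bmod q$. Hence $\sum_{t\in\mathcal B}\nu(t)\gg(\eta/q)^rP^N$.

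Since $\#\mathcal B\ll(\eta/q)^rP^D$, the mean of $\nu$ over $\mathcal B$ is $\gg P^{N-D}$, with a constant independent of $\Lambda$. For $\Lambda$ large enough, \eqref{eq:compare} gives $\nu(0)>0$. \qed

\section{Choice of the subspace}\label{sec:choice}

\subsection{Large primes}
Call a subspace \emph{good} if it is non-degenerate, has dimension $j$, and has $\rho\ge b$.

\begin{lemma}\label{lem:modp}
There is $p_0=p_0(d,r,j,s)$ with the following property. Let $p>p_0$, and let $V\subset\F_p^n$ contain a good subspace. For any $Z,T_1,a$ over $\F_p$, the non-singular solutions of \eqref{eq:Y} form a proportion at least $p^{-r}(1-p^{-2})$ of $V^s$.
\end{lemma}

\begin{proof}
Fixing the component of $Y$ orthogonal to the good subspace only changes $Z$ and $T_1$. So we may assume that $V$ is good. Write \eqref{eq:Y} as $g(Y)=0$. The proportion of solutions is
\[
p^{-r}\sum_{c\in\F_p^r}\mathbb E_Y\,\ex(c\cdot g(Y)/p).
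\]
A singular solution is a critical point of $c\cdot g$ for some $c\ne0$. It suffices to show that the terms with $c\ne0$, and the singular solutions, each contribute $O(p^{-r-3})$.

In case (G), the leading form of $c\cdot g$ has rank at least $b$ for every $c\ne0$. By Weyl differencing and (R3), each average is $O(p^{-b/2^{d-1}})$. By (R2), the singular solutions have proportion $O(p^{r-b})$. Both bounds suffice.

In case (Q), the average is at most $p^{-b/2}$ in absolute value if $c$ involves $F$. Otherwise $c$ corresponds to a symmetric matrix of some rank $\tau\ge1$. There are $O(p^{\tau s})$ such matrices, and each gives at most $p^{-\tau j/2}$. This deals with the terms $c\ne0$.

Critical points for $c$ involving $F$ have proportion $O(p^{r-b})$. Any other singular solution satisfies $Yw=0$ for some non-zero $w\in\F_p^s$. Fix $w$ and detect this condition by additive characters, which changes only the linear part of the phase. The $c$ involving $F$ then contribute $O(p^{-b/2})$. The remaining $c$ contribute $p^{-R}$ times the proportion of $Y$ with $Yw=0$ and $Q[Y]=T_1$. By the previous paragraph with $s-1$ columns, that proportion is $O(p^{-j-s(s-1)/2})$. Summing over $w$ gives $O(p^{s-b/2}+p^{-r+2s-j})$, which suffices.
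\end{proof}

\subsection{The prescribed places}
Let $V$ be a non-degenerate subspace of dimension $2j$, orthogonal to the last $m-s$ columns of $X$. Then $X=Z+(Y,0)$ with $Z\in(V^\perp)^m$ and $Y\in V^s$. We call $V$ \emph{adapted} to $X$ if $\det Q[Z]\ne0$ and the map $Y'\mapsto(Q[Y'],F(Z+(Y',0)))$ on $V^s$ is a submersion at $Y$.

\begin{lemma}\label{lem:adapted}
Let $v$ be a place of $\Q$.
\begin{enumerate}
\item Every neighbourhood of a regular $X_v\in\Mat_{n\times m}(\Q_v)$ contains a point $X$ with $\Phi(X)=\Phi(X_v)$ which has an adapted subspace over $\Q_v$.
\item If $V$ is adapted to $X$, then every subspace close to $V$ is adapted to some $X'$ close to $X$ with $\Phi(X')=\Phi(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We count dimensions over $\overline\Q_v$. The variety $\mathcal X=\{X:Q[X]=Q[X_v]\}$ is homogeneous under $\mathrm{SO}_n$. Let $\mathcal J$ consist of the pairs $(X,V)$ as above with $X\in\mathcal X$, $\det Q[Z]\ne0$ and $\rk Y=s$.

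For fixed $X$, these are non-empty open conditions on the subspaces $V$ orthogonal to the last $m-s$ columns. Indeed, the first holds for non-degenerate $V\subset X^\perp$. The second holds generically, because the columns of $X$ are independent. So $\mathcal J$ is open in a Grassmann bundle over $\mathcal X$, and it surjects onto $\mathcal X$.

We claim that the pairs which are not adapted have codimension greater than $R$ in $\mathcal J$. If $\rho(V)<b$, the same holds for all $j$-dimensional subspaces of $V$. By \eqref{eq:H} and a count on the flag variety, such $V$ have codimension greater than $R$ in $\Gr(2j,n)$. The map $\mathcal J\to\Gr(2j,n)$ is equivariant, and its image is the open orbit. So the corresponding pairs also have codimension greater than $R$.

Now fix $V$ with $\rho(V)\ge b$, and fix $Z$. The fibre of $\mathcal J$ over $(V,Z)$ consists of the $Y$ of rank $s$ with a given Gram matrix. It has codimension $r-R$ in $V^s$. If $V$ is not adapted, then $Y$ is a critical point of $c\cdot(Q[Y],F(Z+(Y,0)))$ for some $c\ne0$. This $c$ involves $F$, since $\rk Y=s$. In both cases (Q) and (G), the leading form of this polynomial has rank at least $b$. By (R2), such $Y$ have codimension at least $b-r+1$ in $V^s$. They therefore have codimension greater than $R$ in the fibre, and the claim follows.

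Let $\mathcal C$ be the component of the fibre of $\Phi$ through the smooth point $X_v$. It has codimension $R$ in $\mathcal X$. So its preimage in $\mathcal J$ contains an adapted pair. The points of $\mathcal C$ with an adapted subspace thus form a non-empty Zariski open subset. The $\Q_v$-points of $\mathcal C$ near $X_v$ are Zariski dense, so one of them lies in this subset. Its adapted subspaces form a non-empty open subset of a Grassmannian, which has a $\Q_v$-point.

(2) Restrict $\Phi$ to the linear space of matrices whose last $m-s$ columns are orthogonal to $V$. This restriction is a submersion at $X$. Indeed, varying $Z$ produces all directions in $\Sym_m$, and varying $Y$ with $Q[Y]$ fixed produces the other $R$ directions. The linear space depends analytically on $V$. Apply the implicit function theorem, noting that the remaining conditions are open.
\end{proof}

\subsection{A rational subspace}

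\begin{proposition}\label{prop:V}
There is a finite set of primes $\Sigma_0\ni2$ with the following property. Let $\Sigma\supset\Sigma_0\cup\{\infty\}$ be finite, and let $X_v\in\mathcal U_v$ be regular for $v\in\Sigma$. Then there is $V\subset\Q^n$ of dimension $2j$, with $\rho(V)\ge b$, such that:
\begin{enumerate}
\item for $v\in\Sigma$, $V\otimes\Q_v$ is adapted to some $X'_v\in\mathcal U_v$ with $\Phi(X'_v)=\Phi(X_v)$;
\item for $p\notin\Sigma$, the reduction of $V\cap\Z^n$ contains a good subspace;
\item for $p\notin\Sigma$, the form on the reduction of $V^\perp\cap\Z^n$ has rank at least $m+6$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the scheme $\Mat_{n\times j}$ over $\Z$. By Chevalley's theorem, the matrices whose columns span a good subspace form a constructible set. By \eqref{eq:H}, it contains the generic point. So it contains $\{\Delta\ne0\}$ for some non-zero integral polynomial $\Delta$. Let $\Sigma_0$ consist of the primes $p\le p_0$, the divisors of $2\det Q$, and the finitely many $p$ for which $\Delta$ vanishes on all of $\Mat_{n\times j}(\F_p)$.

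For $v\in\Sigma$, take a subspace from Lemma~\ref{lem:adapted}(1). Divide a basis of it into two blocks $E'_v,E''_v$ of $j$ vectors. Choose a rational $E'$ close to all $E'_v$, with $\Delta(E')\ne0$. At all but finitely many $p\notin\Sigma$, the matrix $E'$ is integral and $\Delta(E')$ is a unit. Choose a rational $E''$ close to all $E''_v$ which has these two properties at the remaining primes outside $\Sigma$. Let $V$ be the span of $E'$ and $E''$.

Then $\rho(V)\ge b$ and (2) holds. Lemma~\ref{lem:adapted}(2) gives (1). The reduction in (3) has codimension $2j$ in a non-degenerate space. So its form has rank at least $n-4j\ge m+6$.
\end{proof}

\section{Proof of the main theorems}

\subsection{Proof of Theorem~\ref{thm:tech}}
Take $\Sigma_0$ from Proposition~\ref{prop:V}, and let $\Sigma,\mathcal U_v,\Omega_v$ be as in Definition~\ref{def:LG}. By compactness, it suffices to treat $(T,a)$ in a small neighbourhood of a given point $(T_v,a_v)_v\in\prod\Omega_v$. At the real place, closeness always refers to the quantities rescaled by $P$.

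Proposition~\ref{prop:V} gives $V$, adapted to points $Z_v+(Y_v,0)\in\mathcal U_v$ above $(T_v,a_v)$. Choose bounded neighbourhoods $\mathcal V_v$ of $Z_v$ and $\mathcal W_v$ of $Y_v$ with $\mathcal V_v+(\mathcal W_v,0)\subset\mathcal U_v$. We may assume that
\[
\mathcal W_p=Y_0+E\,\Mat_{2j\times s}(\Z_p)\qquad(p\in\Sigma).
\]
Here $Y_0\in V^s$ has entries in $\Z_\Sigma$, and $E$ is a basis of $V\cap\Z^n$ multiplied by a product of primes in $\Sigma$.

Since $V$ is adapted, the implicit function theorem lets us shrink $\mathcal V_v$ so that the following holds.
\begin{itemize}
\item[($*$)] For $Z\in\mathcal V_v$ and $(T_1,a)$ close to $(Q[Y_v],a_v)$, the system \eqref{eq:Y} has a solution in a fixed compact subset of the interior of $\mathcal W_v$, at which some maximal minor of the Jacobian is bounded away from zero.
\end{itemize}

For large $P$, choose $T_1\in\Sym_s(\Z_\Sigma)$ close to $Q[Y_v]$ for all $v\in\Sigma$. Then $T-\diag(T_1,0)$ is close to $Q[Z_v]$. Apply Proposition~\ref{prop:rep} to the lattice $V^\perp\cap\Z^n$. It gives $\gg P^{m(n-m-2j-6)}$ solutions $Z$ of \eqref{eq:Z}, which lie in the sets $\mathcal V_v$ and have entries in $\Z_\Sigma$.

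Fix one such $Z$ and substitute $Y=Y_0+Eu$ in \eqref{eq:Y}. The denominators of $Z$ and $T_1$ are bounded. After multiplication by a fixed product $q_1$ of primes in $\Sigma$, we therefore obtain an integral system $g(u)=0$ with leading forms $q_1\Phi_V(Eu)$.

We check the hypotheses of Proposition~\ref{prop:circle}, with $C_0$ independent of $Z$ and $P$. Condition (1) holds because $Z=O(P)$, $T_1=O(P^2)$ and $a_i=O(P^{d_i})$. Condition (2) is $(*)$ at the real place. For (3), consider the proportion of solutions modulo $p^t$. For $p\in\Sigma$ it is $\gg p^{-tr}$, by $(*)$ and Hensel's lemma. For $p\notin\Sigma$ it is at least $p^{-tr}(1-p^{-2})$, by Lemma~\ref{lem:modp} and Hensel's lemma. The Chinese remainder theorem now gives (3).

Taking $\delta$ small, we obtain a solution $Y$ of \eqref{eq:Y} in the sets $\mathcal W_v$. Then $X=Z+(Y,0)$ solves \eqref{eq:main} and lies in the sets $\mathcal U_v$. It is integral outside $\Sigma$ because $Z$ and $Y$ are. It is integral at $p\in\Sigma$ because $\mathcal U_p\subset\Mat_{n\times m}(\Z_p)$. Distinct $Z$ give distinct $X$. \qed

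\subsection{Proof of Theorems~\ref{thm:quad} and \ref{thm:gen}}\label{sec:deduce}

\begin{proof}[Proof of Theorem~\ref{thm:quad}]
Put $k=n-m$. Since $R\ge1$, we have $k>3000$. Take
\[
j=\lfloor(k-6)/4\rfloor,\qquad s=\min(m,\lfloor j/128\rfloor),\qquad b=64r.
\]
Then $j\ge k/5$ and $s\ge\min(k,m)/1280$. Hence $R\le js/256$, $r\le3js/256$ and $b\le3js/4$. So (Q) holds, and it remains to verify \eqref{eq:H} for generic $F$.

Fix $V\in\Gr(j,n)$ and $c$ involving $F$. The affine map $F\mapsto c\cdot\Phi_V$ is onto the space of quadratic forms in $js$ variables. The forms of rank less than $b$ have codimension greater than $js-b$. Letting $c$ vary, we see that the $F$ with $\rho(V)<b$ have codimension at least $js/4-r>R$. So the set of pairs $(F,V)$ with $\rho(V)<b$ has codimension greater than $R$. The same is then true of its fibre over each $F$ in a dense open set. Theorem~\ref{thm:tech} applies, and $k-2j-6\ge k/3$.
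\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gen}]
The rank hypothesis says that $\rho(\C^n)\ge k_0$. Take $b=B_dr^2$ and $j=3b$. Then (G) holds and $4j+6\le k_0$. Lemma~\ref{lem:restr} gives \eqref{eq:H}. Apply Theorem~\ref{thm:tech}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lin}]
The forms $F_i$ remain independent on restriction to a suitable set of $R$ matrix entries. After permuting the columns, these entries lie in the first $s\le R$ columns. The rank hypothesis of Theorem~\ref{thm:gen} is then automatic. Apply that theorem with $d=2$ and $r\le2R^2$.
\end{proof}

\end{document}
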